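\documentclass[11pt]{article}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm,empheq,xcolor}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{nosep,label=\textup{(\roman*)}}
\usepackage[margin=0.95in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\definecolor{myblue}{rgb}{0.9,0.9,0.98}
\newcommand*\mybluebox[1]{\colorbox{myblue}{\hspace{1em}#1\hspace{1em}}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\PP}{\mathcal P}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\re}{\operatorname{Re}}
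\newcommand{\im}{\operatorname{Im}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cconv}{\overline{\operatorname{conv}}\,}
\newcommand{\scal}[2]{\langle{#1},{#2}\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\weakly}{\rightharpoonup}
\allowdisplaybreaks

\title{\textsf{A characterization of the Trotter--Kato product formulas\\
that converge for all form sums}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Trotter--Kato product formula approximates the evolution generated by a form
sum of nonnegative self-adjoint operators by products of functions of the
summands. In imaginary time, the known conditions on these functions are only
sufficient, and they exclude the split Crank--Nicolson scheme.
We determine exactly which functions give a formula that converges for all
densely defined form sums. The answer covers any number of factors and every
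time direction in the closed right half-plane. In imaginary time, it attaches
angles to the factors and requires that these add up to at most $\pi$.
It follows that the split Crank--Nicolson scheme converges for every form sum
of two operators and can diverge for three, while other unitary rational
factors work for any number of operators. We also classify the real-valued
Kato functions that are allowed to change sign.
\end{abstract}

{\small
\noindent{\bfseries 2020 Mathematics Subject Classification:}
Primary 47D03, 47B25; Secondary 47A55, 65J08, 81Q30.

\noindent{\bfseries Keywords:}
admissible function, Cayley transform, form sum, Peaceman--Rachford scheme,
Trotter--Kato product formula, unitary group.
}

\section{Introduction}

In this paper,
\begin{empheq}[box=\mybluebox]{equation}
\text{$X$ is a separable infinite-dimensional complex Hilbert space,}
\end{empheq}
with inner product $\scal{\cdot}{\cdot}$, linear in the first variable, and
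norm $\norm{\cdot}$. We fix an integer $m\ge2$ and put $I=\{1,\dots,m\}$.
By a \emph{system} we mean a family $(A_j)_{j\in I}$ of nonnegative
self-adjoint operators on $X$ such that $Q=\bigcap_{j\in I}\dom A_j^{1/2}$ is
dense. Its \emph{form sum} is the nonnegative self-adjoint operator $C$
associated with the closed form
\begin{equation}
\mathfrak c(z,u)=\sum_{j\in I}\scal{A_j^{1/2}z}{A_j^{1/2}u}\qquad(z,u\in Q).
\end{equation}
We also fix $\omega\in\CC$ with $|\omega|=1$ and $\re\omega\ge0$; real time
corresponds to $\omega=1$ and imaginary time to $\omega=\ii$.
A Borel function $\varphi\colon\left[0,+\infty\right[\to\CC$ is
\emph{admissible} if
\begin{equation}
|\varphi|\le1,\qquad\varphi(0)=1,\qquad
\lim_{x\downarrow0}\frac{1-\varphi(x)}{x}=\omega .
\end{equation}
For $\omega=\ii$ this notion comes from \cite{EINZ}. Our standing assumption
is that
\begin{empheq}[box=\mybluebox]{equation}
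\text{$\Phi=(\varphi_1,\dots,\varphi_m)$ is a tuple of admissible functions.}
\end{empheq}
Given a system and $\tau\ge0$, one step of the associated product formula is
the contraction
\begin{empheq}[box=\mybluebox]{equation}
\label{e:T}
T_\tau=\varphi_m(\tau A_m)\cdots\varphi_1(\tau A_1).
\end{empheq}
We call $\Phi$ \emph{universal} if, for every system,
\begin{equation}
\label{e:formula}
T_{t/n}^{\,n}\to e^{-t\omega C}\quad
\text{strongly, uniformly for $t$ in bounded subsets of
$\left[0,+\infty\right[$.}
\end{equation}
The usual route to \eqref{e:formula} is the following result; see
\cite[Theorem~1.1]{Chernoff}.

\begin{fact}[Chernoff]
\label{f:chernoff}
Let $(T_\tau)_{\tau\ge0}$ be linear contractions on $X$ with $T_0=\Id$, and
let $-G$ generate a strongly continuous contraction semigroup. If
$(\Id+\tau^{-1}(\Id-T_\tau))^{-1}\to(\Id+G)^{-1}$ strongly as
$\tau\downarrow0$, then $T_{t/n}^{\,n}\to e^{-tG}$ strongly, uniformly for $t$
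in bounded subsets of $\left[0,+\infty\right[$.
\end{fact}

Trotter's theorem \cite{Trotter} gives \eqref{e:formula} for exponentials when
the operator sum is essentially self-adjoint. In real time this hypothesis is
superfluous: Kato \cite{Kato} proved that a pair of admissible functions with
values in $[0,1]$ is universal, and Kato and Masuda \cite{KM} treated several
summands and nonlinear semigroups. What survives in imaginary time is a
long-standing question, motivated by the Feynman integral; see
\cite[Section~1]{EN} and \cite[Problem~11.3.9]{JL}. Convergence after
averaging in $t$ was studied in \cite{Cachia,EN,ENZ}. As for
\eqref{e:formula} itself, Ichinose \cite{Ichinose} obtained it for
exponentials modified at high energies, and Lapidus \cite{Lapidus} for
$\varphi_1(x)=\varphi_2(x)=(1+\ii x)^{-1}$. The most general result of this
kind that we know is due to Exner, Neidhardt and Zagrebnov \cite{ENZ}: if
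$\omega=\ii$ and $m=2$, then
\begin{equation}
\label{e:ENZ}
\re\varphi_1\ge0,\quad\im\varphi_1\le0,\quad\im\varphi_2\le0
\qquad\Longrightarrow\qquad\text{$\Phi$ is universal.}
\end{equation}
This does not cover two copies of the Cayley transform $(2-\ii x)/(2+\ii x)$,
i.e., the split Crank--Nicolson scheme, and it leaves open the problem of
finding all universal tuples.

\emph{Contribution.}
We solve this problem for every $m$ and every $\omega$.
Theorem~\ref{t:main} states that $\Phi$ is universal if and only if $0$ lies
outside the closed convex hull of an explicit subset of $\CC$. If this
condition fails, then for some system $(T_{1/n}^{\,n})_{n\ge1}$ does not even
have a weak limit. In imaginary time the condition says that there exist
$L\ge0$, $\varepsilon>0$ and angles $\theta_j\in\left]0,\pi\right[$ with
$\theta_1+\dots+\theta_m\le\pi$ such that
\begin{empheq}[box=\mybluebox]{equation}
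\label{e:angle}
L\big(1-|\varphi_j(x)|^2\big)-2\im\varphi_j(x)\ge
\Big(\cot\theta_j+\frac{\varepsilon}{x}\Big)|1-\varphi_j(x)|^2
\quad(j\in I,\ x>0).
\end{empheq}
This contains \eqref{e:ENZ} and shows that its first hypothesis cannot simply
be dropped. The Cayley transform has smallest angle exactly $\pi/2$, so two
Cayley factors are universal and three are not.

The proof of sufficiency, like the earlier ones, verifies the hypothesis of
Fact~\ref{f:chernoff}. The required a priori bound comes from Hermitian forms
that separate the graphs of the factors. Separation of this kind goes back to
Wielandt \cite{Wielandt}, and sums of angles play a similar role in the small
phase theorems of control theory \cite{CCZCQ}. Here the separation carries the
weight $1/x$, which links it to the form domains. For necessity, we turn the
absence of separating forms into finite-dimensional resonances and couple
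infinitely many of them to one vector by a gliding hump argument.

\emph{Organization and notation.}
Section~\ref{s:main} proves the characterization. Section~\ref{s:imag} derives
\eqref{e:angle} and applies it, and Section~\ref{s:real} treats real-valued
functions in real time. We write $\Id$ for the identity, $\weakly$ for weak
convergence and $\cconv$ for the closed convex hull. The Borel functional
calculus is used without comment.

\section{The characterization of universal tuples}
\label{s:main}

For $j\in I$, set $h_j(0)=\omega$ and $h_j(x)=(1-\varphi_j(x))/x$ for $x>0$,
and set $\psi_j(x)=\sqrt x\,h_j(x)$. Both functions are bounded, and $h_j$ is
continuous at $0$. The set $\Omega_j=\{x>0\mid\varphi_j(x)\ne1\}$ contains all
small $x>0$. On $\Omega_j$ we define
\begin{equation}
\label{e:F}
F_j=\frac{1+\varphi_j}{1-\varphi_j}
=\frac{1-|\varphi_j|^2+2\ii\im\varphi_j}{|1-\varphi_j|^2},
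\qquad\text{so that}\qquad
\re F_j\ge0\quad\text{and}\quad\lim_{x\downarrow0}xF_j(x)=2\overline\omega .
\end{equation}
For a tuple $r=(r_j)_{j\in I}$ of vectors in a Hilbert space, put
\begin{equation}
a(r)=2\sum_{j<k}\im\scal{r_j}{r_k}.
\end{equation}
Let $\PP=\{r\in\CC^m\mid r_1+\dots+r_m=0\}$. An element of $\PP$ lists the
edges of a closed planar polygon, and $a(r)$ is, up to sign, four times its
oriented area. For $x\in\Omega=\Omega_1\times\dots\times\Omega_m$ and
$r\in\PP$, set
\begin{equation}
d(x,r)=\sum_{j\in I}F_j(x_j)|r_j|^2+\ii\,a(r),\qquad
W(x,r)=\sum_{j\in I}\frac{|r_j|^2}{x_j}.
\end{equation}
Both are homogeneous of degree two in $r$. The set that decides universality
is
\begin{empheq}[box=\mybluebox]{equation}
S=\big\{d(x,r)\ \big|\ x\in\Omega,\ r\in\PP,\ W(x,r)=1\big\}\subseteq\CC .
\end{empheq}
We call $(\lambda,\mu)\in\CC\times\RR^m$ a \emph{certificate} for $\Phi$ if
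\begin{subequations}
\begin{align}
\re\big(\lambda F_j(x)\big)&\ge\mu_j+\frac1x&&(j\in I,\ x\in\Omega_j),
\label{e:C1}\\
\sum_{j\in I}\mu_j|r_j|^2&\ge(\im\lambda)\,a(r)&&(r\in\PP).
\label{e:C2}
\end{align}
\end{subequations}
One identity will be used twice. Let $z_0,\dots,z_m$ be vectors with
$z_m=z_0$, and let $r_j=z_{j-1}-z_j$. Then
\begin{equation}
\label{e:polygon}
\sum_{j\in I}\scal{z_{j-1}+z_j}{r_j}
=-2\sum_{k<j}\scal{r_k}{r_j}-\sum_{j\in I}\norm{r_j}^2=-\ii\,a(r).
\end{equation}
The first equality uses $z_{j-1}+z_j=2z_0-2\sum_{k<j}r_k-r_j$ and
$\sum_jr_j=0$, and the second uses $\norm{\sum_jr_j}^2=0$.

The a priori bound behind all our convergence results is the following.

\begin{lemma}
\label{l:key}
Let $(\lambda,\mu)$ be a certificate and set $K=4(|\lambda|+|\mu_m|)$. Let
$(A_j)_{j\in I}$ be a system, let $\tau>0$, let $z_0\in X$, and set
$z_j=\varphi_j(\tau A_j)z_{j-1}$ for $j\in I$. Then
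\begin{equation}
\sum_{j\in I}\norm{\psi_j(\tau A_j)z_{j-1}}^2\le K\norm{z_0}\,\norm{z_0-z_m}.
\end{equation}
\end{lemma}

\begin{proof}
For $\xi,\eta\in X$, set
$q_j(\xi,\eta)=\re\big(\lambda\scal{\xi+\eta}{\xi-\eta}\big)
-\mu_j\norm{\xi-\eta}^2$.
Multiplying \eqref{e:C1} by $|1-\varphi_j(x)|^2$ gives
\begin{equation}
|\psi_j(x)|^2\le
\re\big(\lambda(1+\varphi_j(x))(1-\overline{\varphi_j(x)})\big)
-\mu_j|1-\varphi_j(x)|^2 .
\end{equation}
This holds for every $x\ge0$, since both sides vanish where $\varphi_j=1$.
Integration against the spectral measure of $\tau A_j$ at $z_{j-1}$ yields
\begin{equation}
\label{e:key1}
\norm{\psi_j(\tau A_j)z_{j-1}}^2\le q_j(z_{j-1},z_j).
\end{equation}
Now let $r$ be the tuple of edges of the closed polygon
$z_0,\dots,z_{m-1},z_0$. By \eqref{e:polygon}, and by \eqref{e:C2} applied to
each coordinate in an orthonormal basis,
\begin{equation}
\label{e:key2}
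\sum_{j<m}q_j(z_{j-1},z_j)+q_m(z_{m-1},z_0)
=(\im\lambda)\,a(r)-\sum_{j\in I}\mu_j\norm{r_j}^2\le0 .
\end{equation}
Finally, all the $z_j$ have norm at most $\norm{z_0}$, and hence
\begin{equation}
\label{e:key3}
q_m(z_{m-1},z_m)-q_m(z_{m-1},z_0)\le K\norm{z_0}\,\norm{z_0-z_m}.
\end{equation}
Sum \eqref{e:key1} over $j$ and use \eqref{e:key2} and \eqref{e:key3}.
\end{proof}

\begin{proposition}
\label{p:suff}
If $\Phi$ has a certificate, then $\Phi$ is universal.
\end{proposition}

\begin{proof}
Fix a system and $y\in X$. For $\tau>0$, define the following vectors, whose
dependence on $\tau$ we suppress:
\begin{equation}
z_0=\big(\Id+\tau^{-1}(\Id-T_\tau)\big)^{-1}y,\qquad
z_j=\varphi_j(\tau A_j)z_{j-1},\qquad
g_j=\tau^{-1/2}\psi_j(\tau A_j)z_{j-1},
\end{equation}
and $w=y-z_0=\tau^{-1}(z_0-z_m)$. By Fact~\ref{f:chernoff}, it is enough to
show that every sequence $\tau\downarrow0$ has a subsequence along which
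$z_0\to(\Id+\omega C)^{-1}y$.

Since $\norm{z_m}\le\norm{z_0}$, we have $\re\scal{w}{z_0}\ge0$. Thus
$\norm{z_0}^2+\norm{w}^2\le\norm y^2$, and Lemma~\ref{l:key} gives
$\sum_j\norm{g_j}^2\le K\norm y^2$. Pass to a subsequence along which
$z_0\weakly z$ and $g_j\weakly\widehat g_j$ for every $j$. By dominated
convergence, $\varphi_j(\tau A_j)^*\to\Id$ and
$h_j(\tau A_j)^*\to\overline\omega\Id$ strongly. In particular,
$z_j\weakly z$ for every $j$. For $u\in\dom A_j^{1/2}$,
\begin{equation}
\scal{g_j}{u}=\scal{z_{j-1}}{h_j(\tau A_j)^*A_j^{1/2}u}
\to\omega\scal{z}{A_j^{1/2}u}.
\end{equation}
As $A_j^{1/2}$ is self-adjoint, it follows that $z\in\dom A_j^{1/2}$ and
$\widehat g_j=\omega A_j^{1/2}z$. Hence $z\in Q$. For $u\in Q$ we have
\begin{equation}
\scal{y-z_0}{u}=\sum_{j\in I}\tau^{-1}\scal{z_{j-1}-z_j}{u}
=\sum_{j\in I}\scal{g_j}{A_j^{1/2}u}.
\end{equation}
In the limit, $\scal{y-z}{u}=\omega\,\mathfrak c(z,u)$ for all $u\in Q$.
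This means that $z=(\Id+\omega C)^{-1}y$.

It remains to upgrade $z_0\weakly z$ to strong convergence. For $x>0$, set
$\rho_j(x)=(1-|\varphi_j(x)|^2)/(2x)$. Then $\rho_j\ge0$ and
$\rho_j(x)\to\re\omega$ as $x\downarrow0$. Let $N>0$, and let $E_{j,N}$ be the
spectral projection of $A_j$ for $[0,N]$. Then
\begin{equation}
\re\scal{w}{z_0}\ge\frac{\norm{z_0}^2-\norm{z_m}^2}{2\tau}
=\sum_{j\in I}\frac{\norm{z_{j-1}}^2-\norm{z_j}^2}{2\tau}
\ge\sum_{j\in I}\Big(\inf_{\left]0,\tau N\right]}\rho_j\Big)
\norm{A_j^{1/2}E_{j,N}z_{j-1}}^2 .
\end{equation}
The operators $A_j^{1/2}E_{j,N}$ are bounded and the norm is weakly lower
semicontinuous. Letting first $\tau\downarrow0$ and then $N\to\infty$, we get
\[
\liminf\re\scal{w}{z_0}\ge(\re\omega)\,\mathfrak c(z,z)=\re\scal{y-z}{z}.
\]
Since $\norm{z_0}^2=\re\scal{y}{z_0}-\re\scal{w}{z_0}$, this gives
$\limsup\norm{z_0}^2\le\norm z^2$. Therefore $z_0\to z$.
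\end{proof}

We turn to necessity. The next lemma produces a closed orbit of the maps
$u\mapsto b_j+\varphi_j(D_j)(u-b_j)$. The centres $b_j$ have very little
energy, but the number $\gamma$, which will act as an extra term in the limiting
generator, has modulus one.

\begin{lemma}
\label{l:resonance}
Suppose that $0\in\cconv S$, and let $\varepsilon>0$. Then there exist a
finite-dimensional Hilbert space $Y$, nonnegative self-adjoint operators
$(D_j)_{j\in I}$ on $Y$, and vectors $u_0,\dots,u_m,b_1,\dots,b_m$ in $Y$ with
$u_m=u_0$, such that:
\begin{enumerate}
\item\label{l:res:i} $u_j-b_j=\varphi_j(D_j)(u_{j-1}-b_j)$ for every $j\in I$.
\item\label{l:res:ii} $\sum_{j}\scal{D_jb_j}{b_j}\le\varepsilon$.
\item\label{l:res:iii} $\gamma=\sum_{j}\scal{u_j-u_{j-1}}{b_j}$ satisfies
$|\gamma|=1$ and $\re\gamma\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
To a finite list $(x^l,r^l)_{1\le l\le N}$ in $\Omega\times\PP$ we attach the
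numbers $d=\sum_ld(x^l,r^l)$ and $W=\sum_lW(x^l,r^l)$, and the vectors
$r_j=(r_j^l)_l\in\CC^N$. Note that $\sum_jr_j=0$ and $\re d\ge0$. We claim that
there is a list such that
\begin{equation}
\label{e:list}
W\ge1,\qquad0<|d|\le\varepsilon,\qquad
r_1,\dots,r_{m-1}\text{ are linearly independent.}
\end{equation}
By homogeneity, every point of $\conv S$ is the value $d$ of a list with $W=1$.
Start from such a list with $|d|\le\varepsilon/2$. Let $e_1,\dots,e_m$ be the
standard basis of $\CC^m$, and append the $m-1$ pairs
$((x,\dots,x),s(e_l-e_m))$, $1\le l<m$, where $x>0$ is small and $s>0$. This
ensures linear independence and adds $s^2\sum_{l<m}(F_l(x)+F_m(x))$ to $d$.
By \eqref{e:F}, we can fix $x$ so that the last sum is not zero. Then
\eqref{e:list} holds for all small $s$.

Let $\widehat D_j$ be the diagonal matrix with entries $x_j^1,\dots,x_j^N$, and
define
\begin{equation}
\kappa=-\frac{d}{2W},\qquad
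p_j=\tfrac12\big(\Id+F_j(\widehat D_j)\big)r_j,\qquad
\widehat b_j=\kappa\widehat D_j^{-1}r_j,\qquad
t_j=p_j+\widehat b_j .
\end{equation}
Then $(\Id-\varphi_j(\widehat D_j))p_j=r_j$ and
$\sum_j\scal{\widehat D_j^{-1}r_j}{r_j}=W$. Put $s_j=-\sum_{k\le j}r_k$, so
that $s_0=s_m=0$. By \eqref{e:polygon},
$\sum_j\scal{s_{j-1}}{r_j}=\frac12\sum_j\norm{r_j}^2-\frac{\ii}{2}a(r)$.
Consequently,
\begin{equation}
\sum_{j\in I}\scal{t_j-s_{j-1}}{r_j}
=\frac12\sum_{j\in I}\scal{F_j(\widehat D_j)r_j}{r_j}+\frac\ii2a(r)+\kappa W
=\frac d2+\kappa W=0 .
\end{equation}
Together with \eqref{e:list} and $\sum_jr_j=0$, this shows that there is
$\xi\in\CC^N$ such that $\scal{\xi+s_{j-1}}{r_j}=\scal{t_j}{r_j}$ for every
$j\in I$.

Let $Y=\CC^N\oplus\CC$ and $u_j=(\xi+s_j,R)$, where $R>0$ is so large that
$\norm{u_{j-1}}\ge\norm{t_j}$ for every $j\in I$. Choose $\sigma_j\ge0$ with
$\norm{(t_j,\sigma_j)}=\norm{u_{j-1}}$. The pairs $((r_j,0),(t_j,\sigma_j))$
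and $((r_j,0),u_{j-1})$ have the same Gram matrix. Hence there is a unitary
$V_j$ on $Y$ that fixes $(r_j,0)$ and maps $(t_j,\sigma_j)$ to $u_{j-1}$. Set
$D_j=V_j(\widehat D_j\oplus0)V_j^*$ and $b_j=V_j(\widehat b_j,0)$. Since
$u_{j-1}-b_j=V_j(p_j,\sigma_j)$ and $\varphi_j(0)=1$,
\begin{equation}
\big(\Id-\varphi_j(D_j)\big)(u_{j-1}-b_j)=V_j(r_j,0)=(r_j,0)=u_{j-1}-u_j ,
\end{equation}
which is \ref{l:res:i}. Moreover,
\begin{equation}
\sum_{j\in I}\scal{D_jb_j}{b_j}=|\kappa|^2W=\frac{|d|^2}{4W},\qquad
\gamma=-\sum_{j\in I}\scal{r_j}{\widehat b_j}=-\overline\kappa W
=\frac{\overline d}{2}.
\end{equation}
Multiply all the $u_j$ and $b_j$ by $(2/|d|)^{1/2}$. This preserves
\ref{l:res:i} and gives \ref{l:res:iii}. The sum in \ref{l:res:ii} becomes
$|d|/(2W)\le\varepsilon$.
\end{proof}

We now attach such a block, at energies of order $n$, to a given
finite-dimensional family.

\begin{lemma}
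\label{l:attach}
Let $H$ be a finite-dimensional Hilbert space, let $v\in H$ be a unit vector,
and let $(B_j)_{j\in I}$ be nonnegative self-adjoint operators on $H$. Set
$B=\sum_jB_j$ and $P=\scal{\cdot}{v}v$. Let $Y$, $D_j$, $u_j$, $b_j$ and
$\gamma$ be as in Lemma~\ref{l:resonance}. On $H\oplus Y$ define
\begin{equation}
K_j=\scal{\cdot}{v}b_j-\scal{\cdot}{b_j}v,\qquad
R_{j,n}=\exp(K_j/\sqrt n),\qquad
B_{j,n}=R_{j,n}(B_j\oplus nD_j)R_{j,n}^*,
\end{equation}
and $M_n=\varphi_m(B_{m,n}/n)\cdots\varphi_1(B_{1,n}/n)$. Then $R_{j,n}$ is
unitary and:
\begin{enumerate}
\item\label{l:att:i}
$\scal{B_{j,n}v}{v}\le\scal{B_jv}{v}+\scal{D_jb_j}{b_j}$, and
$\scal{B_{j,n}z}{z}=\scal{B_jz}{z}$ whenever $z\in H$ and $z\perp v$.
\item\label{l:att:ii} $M_n^{\,n}v\to e^{-(\omega B+\gamma P)}v$ as
$n\to\infty$.
\item\label{l:att:iii} If $\scal{Bv}{v}\le1/100$, then
$|\scal{M_n^{\,n}v}{v}-1|>1/5$ for all large $n$.
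\end{enumerate}
\end{lemma}

\begin{proof}
The operator $K_j$ is skew-adjoint, so $R_{j,n}$ is unitary. Write
$s=1/\sqrt n$.

\ref{l:att:i}: We have $R_{j,n}^*v=\cos(s\norm{b_j})v-\sigma b_j$ with
$|\sigma|\le s$. This gives the inequality. If $z\in H$ and $z\perp v$, then
$K_jz=0$, so $R_{j,n}^*z=z$.

\ref{l:att:ii}: For $0\le k\le m$, define $J_k\colon H\to H\oplus Y$ by
$J_kz=z+s\scal{z}{v}u_k$. Let $z\in H$ with $\norm z\le1$, and set
$\beta=\scal zv$. All error terms below are uniform in $z$. From
$R_{j,n}^*=\Id-sK_j+\frac{s^2}{2}K_j^2+O(s^3)$ we obtain
\begin{equation}
\label{e:expand}
R_{j,n}^*J_kz=z+s\beta(u_k-b_j)
+s^2\beta\big(\scal{u_k}{b_j}-\tfrac12\norm{b_j}^2\big)v+O(s^3).
\end{equation}
Since $H$ is finite-dimensional, $\varphi_j(s^2B_j)=\Id-s^2\omega B_j+o(s^2)$.
Apply $\varphi_j(s^2B_j)\oplus\varphi_j(D_j)$ to \eqref{e:expand} with $k=j-1$,
use Lemma~\ref{l:resonance}\ref{l:res:i}, and compare with \eqref{e:expand} for
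$k=j$. With $G_j=\omega B_j+\scal{u_j-u_{j-1}}{b_j}P$, the result is
\begin{equation}
\big(\varphi_j(s^2B_j)\oplus\varphi_j(D_j)\big)R_{j,n}^*J_{j-1}z
=R_{j,n}^*J_jz-s^2G_jz+o(s^2).
\end{equation}
Now apply $R_{j,n}$. Both $R_{j,n}$ and $J_j$ differ from the identity by
$O(s)$, so
\begin{equation}
\varphi_j(B_{j,n}/n)J_{j-1}=J_j(\Id-G_j/n)+o(1/n).
\end{equation}
Set $G=\sum_jG_j=\omega B+\gamma P$. Composing these relations and using
$J_m=J_0$, we get $M_nJ_0=J_0(\Id-G/n)+o(1/n)$. Since $\norm{M_n}\le1$ and
$\norm{(\Id-G/n)^k}\le e^{\norm G}$ for $k\le n$, telescoping gives
$M_n^{\,n}J_0=J_0(\Id-G/n)^n+o(1)$. As $J_0$ tends to the inclusion map,
\ref{l:att:ii} follows.

\ref{l:att:iii}: For $t\in[0,1]$, set $f(t)=\scal{e^{-tG}v}{v}$ and
$f_0(t)=\scal{e^{-t\omega B}v}{v}$. Then $|f|\le1$, because $\re\omega\ge0$ and
$\re\gamma\ge0$. Also $|f_0-1|\le1/100$, because $|e^{-\zeta}-1|\le|\zeta|$
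when $\re\zeta\ge0$. Duhamel's formula reads
$f(t)=f_0(t)-\gamma\int_0^tf_0(t-\sigma)f(\sigma)\,d\sigma$. Therefore
\begin{equation}
\Big|f(t)-1+\gamma\int_0^tf(\sigma)\,d\sigma\Big|\le\frac{1}{50},
\end{equation}
and Gronwall's lemma gives $|f(1)-e^{-\gamma}|\le e/50$. Since $|\gamma|=1$,
the exponential series shows that $|e^{-\gamma}-1|\ge3-e$. Thus
$|f(1)-1|\ge3-e-e/50>1/5$, and we conclude by \ref{l:att:ii}.
\end{proof}

\begin{proposition}
\label{p:nec}
Suppose that $0\in\cconv S$. Then there exist a system and $v\in X$ such that
the sequence $(\scal{T_{1/n}^{\,n}v}{v})_{n\ge1}$ does not converge.
\end{proposition}

\begin{proof}
We construct finite-dimensional spaces $X_0\subset X_1\subset\cdots$,
nonnegative self-adjoint operators $A_j^{(\nu)}$ on $X_\nu$, and integers
$N_0<n_1<N_1<n_2<\cdots$. We write $T^{(\nu)}_\tau$ for the product \eqref{e:T}
formed with $(A_j^{(\nu)})_{j\in I}$. Start with $X_0=\CC v$, where
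$\norm v=1$, with $A_j^{(0)}=0$, and with $N_0=1$.

At stage $\nu\ge1$, Lemma~\ref{l:resonance} with $\varepsilon=2^{-\nu}/100$
provides a space $Y_\nu$ and operators $D_j^{(\nu)}$. Apply
Lemma~\ref{l:attach} with $H=X_{\nu-1}$ and $B_j=A_j^{(\nu-1)}$. Set
$X_\nu=X_{\nu-1}\oplus Y_\nu$, $R_j^{(\nu)}=R_{j,n_\nu}$ and
$A_j^{(\nu)}=B_{j,n_\nu}$. Whatever the choice of $n_\nu$,
Lemma~\ref{l:attach}\ref{l:att:i} gives, by induction,
\begin{equation}
\label{e:energy}
\sum_{j\in I}\scal{A_j^{(\nu)}v}{v}\le\frac{1-2^{-\nu}}{100}.
\end{equation}
By Lemma~\ref{l:attach}\ref{l:att:iii} and \eqref{e:energy} at stage $\nu-1$,
we can take $n_\nu>N_{\nu-1}$ so large that
\begin{equation}
\label{e:bad}
\big|\scal{(T^{(\nu)}_{1/n_\nu})^{n_\nu}v}{v}-1\big|>\frac15
\qquad\text{and}\qquad
\sum_{j\in I}\norm{R_j^{(\nu)}-\Id}\le\frac{2^{-\nu}}{100N_{\nu-1}} .
\end{equation}
With $n_\nu$ fixed, set $C^{(\nu)}=\sum_jA_j^{(\nu)}$. As $X_\nu$ is
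finite-dimensional, $T^{(\nu)}_{1/N}=\Id-\omega C^{(\nu)}/N+o(1/N)$, and so
$(T^{(\nu)}_{1/N})^N\to e^{-\omega C^{(\nu)}}$. By \eqref{e:energy},
$|\scal{e^{-\omega C^{(\nu)}}v}{v}-1|\le1/100$. Hence we can take
$N_\nu>n_\nu$ such that
\begin{equation}
\label{e:good}
\big|\scal{(T^{(\nu)}_{1/N_\nu})^{N_\nu}v}{v}-1\big|<\frac1{50}.
\end{equation}

Identify $X$ with $\CC v\oplus\bigoplus_{\nu\ge1}Y_\nu$, and let
$\Lambda_j=0\oplus\bigoplus_{\nu\ge1}n_\nu D_j^{(\nu)}$. This operator is
nonnegative and self-adjoint. Extend $R_j^{(\nu)}$ by the identity on
$X_\nu^\perp$, and put $U_j^{(\nu)}=R_j^{(\nu)}\cdots R_j^{(1)}$. By induction,
$X_\nu$ reduces $U_j^{(\nu)}\Lambda_jU_j^{(\nu)*}$, and the part of this
operator in $X_\nu$ is $A_j^{(\nu)}$. By \eqref{e:bad}, $U_j^{(\nu)}$ converges
in norm to a unitary operator $U_j$, and
\begin{equation}
\label{e:tail}
\sum_{j\in I}\norm{U_j-U_j^{(\nu)}}\le\frac1{100N_\nu}.
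\end{equation}
Define $A_j=U_j\Lambda_jU_j^*$.

We check that $(A_j)_{j\in I}$ is a system. Let $z\in X_\nu$, and assume that
either $z=v$ or $z\perp v$. By \eqref{e:energy} in the first case and
Lemma~\ref{l:attach}\ref{l:att:i} in the second, the numbers
\[
\norm{\Lambda_j^{1/2}U_j^{(k)*}z}^2=\scal{A_j^{(k)}z}{z}\qquad(k\ge\nu)
\]
are bounded. Since $U_j^{(k)*}z\to U_j^*z$ and the graph of $\Lambda_j^{1/2}$
is weakly closed, we get $U_j^*z\in\dom\Lambda_j^{1/2}$, i.e.,
$z\in\dom A_j^{1/2}$. Thus $Q$ contains the dense subspace $\bigcup_\nu X_\nu$.

Finally, for every $n$,
\[
\norm{\varphi_j(A_j/n)-U_j^{(\nu)}\varphi_j(\Lambda_j/n)U_j^{(\nu)*}}
\le2\norm{U_j-U_j^{(\nu)}}.
\]
All factors are contractions, so \eqref{e:tail} implies that
$\norm{T_{1/n}^{\,n}v-(T^{(\nu)}_{1/n})^nv}\le1/50$ whenever $n\le N_\nu$. In
view of \eqref{e:bad} and \eqref{e:good}, the number
$|\scal{T_{1/n}^{\,n}v}{v}-1|$ exceeds $9/50$ for $n=n_\nu$ and is less than
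$2/50$ for $n=N_\nu$.
\end{proof}

\begin{theorem}[universal tuples]
\label{t:main}
The following are equivalent:
\begin{enumerate}
\item\label{t:i} $\Phi$ is universal.
\item\label{t:ii} For every system, $(T_{1/n}^{\,n})_{n\ge1}$ converges in the
weak operator topology.
\item\label{t:iii} $0\notin\cconv S$.
\item\label{t:iv} $\Phi$ has a certificate.
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{t:i}$\Rightarrow$\ref{t:ii}: Take $t=1$ in \eqref{e:formula}.
\ref{t:ii}$\Rightarrow$\ref{t:iii}: Proposition~\ref{p:nec}.
\ref{t:iv}$\Rightarrow$\ref{t:i}: Proposition~\ref{p:suff}.

\ref{t:iii}$\Rightarrow$\ref{t:iv}: Separation in the plane gives
$\lambda\in\CC$ such that $\re(\lambda s)\ge1$ for all $s\in S$. By
homogeneity, $\re(\lambda d(x,r))\ge W(x,r)$ on $\Omega\times\PP$. With
$f_j(x)=\re(\lambda F_j(x))-1/x$, this reads
\begin{equation}
\label{e:sep}
\sum_{j\in I}f_j(x_j)|r_j|^2\ge(\im\lambda)\,a(r)\qquad(x\in\Omega,\ r\in\PP).
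\end{equation}
The choice $r=e_j-e_k$ with $k\ne j$ gives $f_j(x_j)+f_k(x_k)\ge0$. Hence
$\mu_j=\inf_{\Omega_j}f_j$ is finite, and \eqref{e:C1} holds. Taking the
infimum over $x$ in \eqref{e:sep} gives \eqref{e:C2}.
\end{proof}

\begin{corollary}[two factors]
\label{c:two}
Suppose that $m=2$. Then $\Phi$ is universal if and only if
\begin{equation}
0\notin\cconv\Big\{\frac{xy}{x+y}\cdot
\frac{1-\varphi_1(x)\varphi_2(y)}{(1-\varphi_1(x))(1-\varphi_2(y))}
\ \Big|\ x\in\Omega_1,\ y\in\Omega_2\Big\}.
\end{equation}
\end{corollary}

\begin{proof}
Here $\PP=\CC\cdot(1,-1)$ and $a=0$ on $\PP$, so $S$ consists of the numbers
$\frac{xy}{x+y}(F_1(x)+F_2(y))$. The displayed set is $\frac12S$.
\end{proof}

\begin{example}[Crank--Nicolson and Peaceman--Rachford]
\label{ex:PR}
Suppose that $m=2$ and $\varphi_1(x)=\varphi_2(x)=(2-\omega x)/(2+\omega x)$.
Then:
\begin{enumerate}
\item\label{ex:PR:i} $\Phi$ is universal.
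\item\label{ex:PR:ii} Let $(A_1,A_2)$ be a system, let $u\in\dom A_1$, and
write $\sigma=\omega t/(2n)$. Then, uniformly for bounded $t\ge0$,
\begin{equation}
\label{e:PR}
\big[(\Id+\sigma A_1)^{-1}(\Id-\sigma A_2)(\Id+\sigma A_2)^{-1}
(\Id-\sigma A_1)\big]^nu\to e^{-t\omega C}u .
\end{equation}
\end{enumerate}
\end{example}

\begin{proof}
\ref{ex:PR:i}: We have $F_j(x)=2\overline\omega/x$, so
$S=\{2\overline\omega\}$.
\ref{ex:PR:ii}: The left side of \eqref{e:PR} equals
$(\Id+\sigma A_1)^{-1}T_{t/n}^{\,n}(u+\sigma A_1u)$, and the contractions
$(\Id+\sigma A_1)^{-1}$ tend strongly to $\Id$. Now use \ref{ex:PR:i}.
\end{proof}

The left side of \eqref{e:PR} is the Peaceman--Rachford scheme \cite{PR}. Its
classical convergence theory \cite{LM} assumes that the operator sum is
maximally monotone. Example~\ref{ex:PR} needs no such assumption. It applies,
for instance, with $\omega=\ii$, $A_1=-\Delta$ and $A_2=V$ on $L^2(\RR^d)$, for
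every $V$ such that $0\le V\in L^1_{\rm loc}(\RR^d)$.

\section{The case $\omega=\ii$}
\label{s:imag}

In this section,
\begin{empheq}[box=\mybluebox]{equation}
\omega=\ii .
\end{empheq}
Let $\varphi$ be admissible, and set $F=(1+\varphi)/(1-\varphi)$ where
$\varphi\ne1$. We say that $\theta\in\left]0,\pi\right[$ is an \emph{angle for}
$\varphi$ if there exist $L\ge0$ and $\varepsilon>0$ such that
\begin{equation}
\label{e:defangle}
L\re F(x)-\im F(x)\ge\cot\theta+\frac\varepsilon x
\qquad\text{whenever $\varphi(x)\ne1$.}
\end{equation}
By \eqref{e:F}, this is the inequality in \eqref{e:angle}. It persists when $L$
is increased or $\varepsilon$ is decreased, so finitely many functions can
always share the same $L$ and $\varepsilon$.

We need a weighted discrete isoperimetric inequality. Inequalities of this type
are well known (see \cite{Izmestiev} and the references there), and we include
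a proof of the form that we use.

\begin{lemma}
\label{l:iso}
Let $\theta_1,\dots,\theta_m$ lie in $\left]0,\pi\right[$. Then
$\sum_j(\cot\theta_j)|r_j|^2\ge a(r)$ for every $r\in\PP$ if and only if
$\sum_j\theta_j\le\pi$.
\end{lemma}

\begin{proof}
We use induction on $m$. Put $\alpha=\cot\theta_1$ and $\beta=\cot\theta_2$, so
that $\alpha+\beta=\sin(\theta_1+\theta_2)/(\sin\theta_1\sin\theta_2)$. If
$m=2$, then $a=0$ on $\PP$, and both conditions say that $\alpha+\beta\ge0$.
Now let $m\ge3$.

\noindent\textsc{Case~1:} $\theta_1+\theta_2\ge\pi$. Then
$\sum_j\theta_j>\pi$ and $\alpha+\beta\le0$. For $t>0$ and
$r=(t,-t-\ii,\ii,0,\dots,0)$, the inequality reads
$(\alpha+\beta)t^2+\beta+\cot\theta_3\ge2t$, which fails for large $t$. So both
conditions are false.

\noindent\textsc{Case~2:} $\theta_1+\theta_2<\pi$. Then $\alpha+\beta>0$ and
$\cot(\theta_1+\theta_2)=(\alpha\beta-1)/(\alpha+\beta)$. Expanding the squares
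shows that
\begin{equation}
\alpha|r_1|^2+\beta|r_2|^2-2\im(r_1\overline{r_2})
=\cot(\theta_1+\theta_2)|r_1+r_2|^2
+\frac{|(\alpha-\ii)r_1-(\beta+\ii)r_2|^2}{\alpha+\beta}.
\end{equation}
For any prescribed value of $r_1+r_2$, the last term vanishes when
$r_1=(\beta+\ii)(r_1+r_2)/(\alpha+\beta)$. Moreover,
$a(r)=2\im(r_1\overline{r_2})+a(r_1+r_2,r_3,\dots,r_m)$. Hence the inequality
holds for $(\theta_1,\dots,\theta_m)$ if and only if it holds for
$(\theta_1+\theta_2,\theta_3,\dots,\theta_m)$, and the induction hypothesis
applies.
\end{proof}

\begin{theorem}[imaginary time]
\label{t:imag}
$\Phi$ is universal if and only if there exist angles $\theta_j$ for
$\varphi_j$, $j\in I$, such that $\theta_1+\dots+\theta_m\le\pi$.
\end{theorem}

\begin{proof}
Suppose that $\Phi$ is universal. By Theorem~\ref{t:main}, it has a certificate
$(\lambda,\mu)$. Multiply \eqref{e:C1} by $x$ and let $x\downarrow0$. Since
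$xF_j(x)\to-2\ii$, we get $2\im\lambda\ge1$. Set $\varepsilon=1/\im\lambda$,
write $\varepsilon\lambda=L+\ii$, and define $\theta_j\in\left]0,\pi\right[$ by
$\cot\theta_j=\varepsilon\mu_j$. Then \eqref{e:C1} becomes \eqref{e:defangle}
for $(\varphi_j,\theta_j)$. Because $\re F_j\ge0$, we may replace $L$ by
$\max\{L,0\}$. By Lemma~\ref{l:iso}, \eqref{e:C2} gives $\sum_j\theta_j\le\pi$.

Conversely, given such angles with common $L$ and $\varepsilon$, set
$\lambda=(L+\ii)/\varepsilon$ and $\mu_j=(\cot\theta_j)/\varepsilon$. By
Lemma~\ref{l:iso}, this is a certificate.
\end{proof}

The angles of a given function are easy to find.

\begin{proposition}
\label{p:angles}
Let $\varphi$ be admissible and let $\theta\in\left]0,\pi\right[$. Then:
\begin{enumerate}
\item\label{p:a:i} If $\inf(L\re F-\im F)>\cot\theta$ for some $L\ge0$, then
$\theta$ is an angle for $\varphi$.
\item\label{p:a:ii} If $\im\varphi\le0$ and $\theta>\pi/2$, then $\theta$ is an
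angle for $\varphi$.
\item\label{p:a:iii} If $\im\varphi\le0$, $\re\varphi\ge0$ and $\theta>\pi/4$,
then $\theta$ is an angle for $\varphi$.
\item\label{p:a:iv} If $\sup_{x\ge\delta}|\varphi(x)|<1$ for every $\delta>0$,
then $\theta$ is an angle for $\varphi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $-x\im F(x)\to2$ as $x\downarrow0$, there is $\delta>0$ such that
\eqref{e:defangle} holds on $\left]0,\delta\right[$ for all $L\ge0$ and all
$\varepsilon\le1$. It remains to consider $x\ge\delta$.

\ref{p:a:i}: Take $\varepsilon\le1$ so small that $\cot\theta+\varepsilon/\delta$
does not exceed the infimum.

\ref{p:a:ii}\&\ref{p:a:iii}: In both cases $\re F\ge0\ge\im F$, so
$\re F-\im F\ge|F|\ge0$. If $\re\varphi\ge0$, then $|F|\ge1$. Apply
\ref{p:a:i} with $L=1$.

\ref{p:a:iv}: On $\left[\delta,+\infty\right[$, the function $F$ is bounded and
$\inf\re F>0$. Take $\varepsilon=1$ and $L$ large.
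\end{proof}

Since $\pi/4+\pi/2<\pi$, items \ref{p:a:ii} and \ref{p:a:iii} recover
\eqref{e:ENZ}. Item \ref{p:a:iv} gives the following extension of Lapidus's
formula.

\begin{corollary}
Suppose that $\sup_{x\ge\delta}|\varphi_j(x)|<1$ for every $\delta>0$ and every
$j\in I$. Then $\Phi$ is universal. In particular, this holds for
$\varphi_j(x)=(1+\ii x/k_j)^{-k_j}$, for all positive integers $k_1,\dots,k_m$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:imag} with $\theta_j=\pi/m$.
\end{proof}

For unimodular functions $\re F=0$, so $L$ plays no role, and the bound $\pi$
becomes a real restriction.

\begin{example}[unitary rational factors]
\label{ex:chi}
For $\theta\in\left]0,\pi\right[$, set
\begin{equation}
\chi_\theta(x)=\frac{2+(\cot\theta-\ii)x}{2+(\cot\theta+\ii)x}.
\end{equation}
Then $\chi_\theta$ is admissible, $|\chi_\theta|=1$, and:
\begin{enumerate}
\item\label{ex:chi:i} $(\chi_{\theta_1},\dots,\chi_{\theta_m})$ is universal if
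and only if $\theta_1+\dots+\theta_m\le\pi$.
\item\label{ex:chi:ii} For every $m$, the tuple
$(\chi_{\pi/m},\dots,\chi_{\pi/m})$ is universal.
\item\label{ex:chi:iii} The tuple of $m$ Cayley transforms
$\chi_{\pi/2}(x)=(2-\ii x)/(2+\ii x)$ is universal if and only if $m=2$.
\end{enumerate}
\end{example}

\begin{proof}
For $\varphi=\chi_\theta$ we compute $F(x)=-\ii(\cot\theta+2/x)$. Thus the set
of angles for $\chi_\theta$ is $\left[\theta,\pi\right[$, and
Theorem~\ref{t:imag} gives \ref{ex:chi:i}. The other two items are special
cases.
\end{proof}

Our last example in this section shows that the term $\varepsilon/x$ in
\eqref{e:defangle} is essential, and that a single factor can rule out
universality.

\begin{example}
\label{ex:fail}
\begin{enumerate}
\item\label{ex:f:i} Let $\varphi(x)=e^{-\ii\min\{x,\pi\}}$. Then
$\im\varphi\le0$, but $(\varphi,\varphi)$ is not universal. Hence the
hypothesis $\re\varphi_1\ge0$ cannot be deleted from \eqref{e:ENZ}.
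\item\label{ex:f:ii} No universal tuple contains $e^{-\ii x}$ or its $[2/2]$
Pad\'e approximant $(12-x^2-6\ii x)/(12-x^2+6\ii x)$.
\end{enumerate}
\end{example}

\begin{proof}
\ref{ex:f:i}: Here $F(x)=0$ for $x\ge\pi$. So every angle for $\varphi$ is
strictly greater than $\pi/2$.

\ref{ex:f:ii}: For these two functions $\re F=0$, while $-\im F(x)$ equals
$\cot(x/2)$ and $2/x-x/6$, respectively. Both expressions are unbounded below,
so neither function has an angle.
\end{proof}

\section{The case $\omega=1$ and real-valued functions}
\label{s:real}

Finally, suppose that
\begin{empheq}[box=\mybluebox]{equation}
\text{$\omega=1$ and $\varphi_1,\dots,\varphi_m$ take values in $[-1,1]$.}
\end{empheq}
Kato's theorem concerns nonnegative functions. The next result shows that
negative values are harmless and that only the approach to $-1$ matters.

\begin{theorem}[real time]
\label{t:real}
$\Phi$ is universal if and only if at least one of the following holds:
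\begin{enumerate}
\item\label{t:r:i} $\inf_{x\ge0}(1+x)(1+\varphi_j(x))>0$ for every $j\in I$.
\item\label{t:r:ii} $\inf_{x\ge0}\varphi_j(x)>-1$ for all $j\in I$ with at most
one exception.
\end{enumerate}
\end{theorem}

\begin{proof}
The functions $F_j$ are real and nonnegative. Hence $S$ lies in the closed
right half-plane. Replacing $r$ by $\overline r$ shows that $S$ is symmetric
about the real axis. Therefore $0\notin\cconv S$ if and only if
$\inf_{s\in S}\re s>0$. By Theorem~\ref{t:main}, $\Phi$ is universal if and
only if there is $\varepsilon>0$ such that
\begin{equation}
\label{e:real}
\sum_{j\in I}F_j(x_j)|r_j|^2\ge\varepsilon\,W(x,r)
\qquad(x\in\Omega,\ r\in\PP).
\end{equation}

Suppose that \ref{t:r:i} holds. By admissibility, there is $c>0$ such that
$1-\varphi_j(x)\le cx/(1+x)$ for all $x$ and $j$. Thus
$F_j(x)\ge\varepsilon/x$ for some $\varepsilon>0$, and \eqref{e:real} follows.

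Suppose that \ref{t:r:ii} holds. Then there exist $k\in I$ and $\beta>0$ such
that $F_j\ge\beta$ for every $j\ne k$. For $r\in\PP$, the Cauchy--Schwarz
inequality gives $\sum_j|r_j|^2\le m\sum_{j\ne k}|r_j|^2$. By \eqref{e:F},
there is $\delta>0$ such that $F_j(x)\ge1/x$ for $x<\delta$. Hence
$1/x\le F_j(x)+1/\delta$ on $\Omega_j$, and
\begin{equation}
W(x,r)\le\sum_{j\in I}F_j(x_j)|r_j|^2+\frac1\delta\sum_{j\in I}|r_j|^2
\le\Big(1+\frac{m}{\beta\delta}\Big)\sum_{j\in I}F_j(x_j)|r_j|^2 .
\end{equation}
This is \eqref{e:real}.

Conversely, suppose that \eqref{e:real} holds and that \ref{t:r:i} fails for
some index $k$. Then there is $x\in\Omega_k$ with $xF_k(x)\le\varepsilon/2$.
Let $j\ne k$ and $y\in\Omega_j$. Taking $r=e_j-e_k$ in \eqref{e:real}, we
obtain $F_j(y)\ge\varepsilon/x-F_k(x)\ge\varepsilon/(2x)$. Thus $\inf F_j>0$,
which means that $\inf\varphi_j>-1$. So \ref{t:r:ii} holds.
\end{proof}

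For example, the Crank--Nicolson function $(2-x)/(2+x)$ satisfies the condition
in \ref{t:r:i}. In real time it may therefore be used for any number of
operators, in contrast with Example~\ref{ex:chi}\ref{ex:chi:iii}. On the other
hand, two copies of $\max\{1-x,-1\}$ do not form a universal pair.

\begin{remark}
The necessity statements above concern convergence for all systems. A tuple
that is not universal may still satisfy \eqref{e:formula} for a given system;
by Trotter's theorem, exponentials do so whenever the operator sum is
essentially self-adjoint.
\end{remark}

\end{document}
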